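\documentclass[12pt]{amsart}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tp}{top}

\begin{document}

\title[Linear spaces and hypersurfaces of any degree]{Generic configurations of linear spaces and the hypersurfaces of any degree containing them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider generic linear spaces of dimensions $m_1\ge m_2\ge\dots\ge m_s$ in $\PP^n$. Carlini, Catalisano and Geramita showed that, if $m_1+m_2<n$, they impose the expected number of conditions on quadrics, and conjectured that the same holds in every degree. We prove the conjecture up to a constant factor in the hypothesis: there is an absolute constant $C$ such that the Hilbert function is the expected one, in every degree and for every $s$, whenever $m_1+Cm_2<n$.
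\end{abstract}

\maketitle

\section{Introduction}

A \emph{configuration of linear spaces} is a finite union $\Lambda=\Lambda_1+\dots+\Lambda_s$ of linear subspaces of $\PP^n$. We write $m_i=\dim\Lambda_i$, with $m_1\ge\dots\ge m_s$, and call $\Lambda$ \emph{generic} if it is a general point of the corresponding product of Grassmannians. The components of a generic configuration are pairwise disjoint exactly when $m_1+m_2<n$. In that case a count of conditions suggests that the Hilbert function is
\begin{equation}\label{expected}
HF(\Lambda,d)=\min\left\{\binom{n+d}{d},\ \sum_{i=1}^s\binom{m_i+d}{d}\right\}.
\end{equation}

Carlini, Catalisano and Geramita \cite{CCG12} computed $HF(\Lambda,2)$ for all generic configurations, and in particular proved (\ref{expected}) for $d=2$ and $m_1+m_2<n$. In \cite{CCG10} they conjectured that, for disjoint components, (\ref{expected}) holds for every $d$. This is elementary for points, and for lines it is the theorem of Hartshorne and Hirschowitz \cite{HH}; see also \cite{AC}. The case of one plane and any number of lines is settled in \cite{CCG10}, and Ballico \cite{Ba} studied one linear space together with many lines. There are now good bounds for the regularity of generic configurations \cite{DS,CT,HHT}, but they do not determine the Hilbert function, and the problem is described as largely open in \cite{HHT}.

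The stationarity lemma of Blomenhofer and Casarotti \cite{BC23,BC25} gives partial information. For spaces of the same dimension $m$ it yields (\ref{expected}) unless $s$ is within about $\binom{m+d}{d}$ of the critical value $\binom{n+d}{d}/\binom{m+d}{d}$. It thus misses the values of $s$ from which all the others follow. Moreover, for $d$ fixed and $m$ proportional to $n$, the critical value stays bounded while the excluded interval grows like $n^d$.

Here we prove (\ref{expected}) \emph{for all $d$ and all $s$} under the single hypothesis
\[
m_1+C\,m_2<n,
\]
where $C$ is an absolute constant (Theorem \ref{main}). So the largest component is arbitrary, and the dimensions of the others may be a fixed fraction of its codimension. Only the constant can be improved: if $m_1+m_2\ge n$, then two components meet and (\ref{expected}) fails for large $d$. The full conjecture is the case $C=1$, which we do not reach. Our proof gives $C=10^{81}$, a value that we have not tried to optimize.

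As in \cite{HH}, we specialize some of the spaces into a hyperplane and use Castelnuovo's sequence. There are two difficulties. First, the residual must impose exactly the right number of conditions, whereas moving one space changes this number by a large amount. To correct the error we let $d+1$ spaces collide, and obtain a limit whose contributions to many successive residuals can be prescribed independently. Second, the spaces must remain small, relative to the ambient space, along every branch of the induction. We ensure this by dividing a sequence of binomial moments of the dimensions almost proportionally between trace and residual.

These tools are set up in Section 2. Section 3 treats spaces so small that a stationarity argument applies; this is where the induction ends. Section 4 contains the induction and the main theorem. In Section 5 we return to the question on decompositions of polynomials raised in \cite{CCG12}.

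\section{Notation and preliminary results}

We work over $\mathbb{C}$. Let $\PP^n=\PP(V)$ and $\Lambda_i=\PP(U_i)$. Since $(I_\Lambda)_d$ is the annihilator of $\sum S^dU_i\subset S^dV$, we have
\[
HF(\Lambda,d)=\dim\,(S^dU_1+\dots+S^dU_s).
\]
For real $m\ge-1$ we put $h_d(m)=\binom{m+d}{d}=\prod_{j=1}^d\frac{m+j}{j}$. For $m\ge0$ and $d\ge1$,
\begin{equation}\label{pascal}
h_d(m)-h_d(m-1)=h_{d-1}(m)=\frac{d}{m+d}\,h_d(m).
\end{equation}

A \emph{piece} of degree $d$ is a set of monomials of degree $d$ in a given finite set of variables. Its \emph{size} is the number of monomials and its \emph{width} is the number of variables. It is \emph{full of dimension $m$} if it consists of all $h_d(m)$ monomials in $m+1$ variables. A \emph{list} is a finite family of pieces of the same degree, in disjoint sets of variables. A list is \emph{independent in $\PP^n$} if some substitution of vectors of $V$ for the variables makes all its monomials linearly independent in $S^dV$. A general substitution then does the same. Thus full pieces stand for generic linear spaces.

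To \emph{cut} a piece at a variable $u$ is to remove $u$ and all the monomials divisible by $u$. The removed monomials, divided by $u$, form the \emph{slice}, a piece of degree $d-1$ in the original variables. Cutting a full piece of dimension $m$ gives a full slice of dimension $m$ and leaves a full piece of dimension $m-1$. A piece with no variables is discarded. If we cut some pieces of a list, once each, the slices form the \emph{residual} and what is left of the list is the \emph{trace}. The following is a form of Castelnuovo's inequality.

\begin{lem}\label{horace}
Let $d\ge2$, and suppose that the cut pieces which are not full have total width at most $n$. If the residual is independent in $\PP^n$ and the trace is independent in $\PP^{n-1}$, then the list is independent in $\PP^n$.
\end{lem}

\begin{proof}
Fix a hyperplane $H=\ker\xi\subset V$. Consider the affine space of substitutions that send all variables into $H$, except possibly those at which we cut. Its general member makes the trace independent.

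It also makes the residual independent. Indeed, start from any substitution that does so. The variables of the cut pieces which are not full go into a hyperplane, which we may assume to be $H$. The slice of a full piece spans $S^{d-1}U$ for some subspace $U$, and we can change the basis of $U$ so that only the cut variable may lie outside $H$.

Take a member with both properties and with $\xi(u)\ne0$ for every cut variable $u$. The derivation extending $\xi$ kills the monomials of the trace. It sends each other monomial to a nonzero multiple of the corresponding monomial of the residual. Hence a linear relation can only involve the trace, and so it is trivial.
\end{proof}

We now describe the collision. Let $d\ge2$ and $b\ge1$, and let $E_0,\dots,E_d$ be full pieces of degree $d$ and widths
\[
2b\ge w_0\ge\dots\ge w_d\ge b.
\]
For an exponent vector $\mu=(\mu_1,\dots,\mu_{2b})$ of degree $d$, let $\tp(\mu)$ be the largest $i$ with $\mu_i>0$, and let $\nu(\mu)=\sum\mu_i(d+1)^i$. The numbers $\nu(\mu)$ are distinct. Choose integers
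\[
0\le c_k\le h_{d-1}(k-1),\qquad k=1,\dots,b.
\]
Among the $h_{d-1}(k-1)$ vectors with $\tp(\mu)=k$, let $Z_k$ consist of the $c_k$ with smallest $\nu(\mu)$. The \emph{adjustable piece} $\Gamma$ has variables $x_1,\dots,x_{2b}$, $y_1,\dots,y_{2b}$, $z_1,\dots,z_b$ and the following monomials:
\begin{itemize}
\item[(a)] for $0\le j<d$ and $\tp(\mu)\le w_j$, the monomial obtained from $x^\mu$ by changing $x$ into $y$ in the $j$ factors of highest index;
\item[(b)] for $\tp(\mu)\le w_d$, the monomial $z_kx^\mu/x_k$ if $\mu\in Z_k$ for some $k$, and $y^\mu$ otherwise.
\end{itemize}
These monomials are distinct, so the size of $\Gamma$ is the total size of $E_0,\dots,E_d$.

\begin{lem}\label{collision}
If a list containing $\Gamma$ is independent in $\PP^n$, then it remains so when $\Gamma$ is replaced by $E_0,\dots,E_d$.
\end{lem}

\begin{proof}
Consider the spans of $E_0,\dots,E_d$ under those substitutions of linear forms in $x,y,z$ which make their monomials independent. Let $\mathcal X$ be the closure of the set of these spans in the Grassmannian. Since independence is an open condition, it suffices to show that $\langle\Gamma\rangle\in\mathcal X$.

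For the $k$-th variable of $E_j$ substitute $x_k+j\zeta y_k$ if $j<d$, and $x_k+y_k+z_k$ if $j=d$, where $z_k=0$ for $k>b$. Let $P_{j,\mu}$ be the part of $(x+y)^\mu$ of degree $j$ in $y$. Taking divided differences at the nodes $0,\zeta,\dots,j\zeta$, we see that the span has generators which tend, as $\zeta\to0$, to the forms
\begin{align*}
&P_{j,\mu} &&(j<d,\ \tp(\mu)\le w_j),\\
&F_\mu=(x+y+z)^\mu-\textstyle\sum_{j<d}P_{j,\mu} &&(\tp(\mu)\le w_d).
\end{align*}
We will give weights to the variables so that the terms of lowest weight of these forms are the monomials of $\Gamma$. Then the forms are independent and their span lies in $\mathcal X$. As $\mathcal X$ is closed and stable under rescaling the variables, $\langle\Gamma\rangle\in\mathcal X$ follows.

If $\tp(\mu)=k$, then $(d+1)^k\le\nu(\mu)\le d(d+1)^k$. So for $k\le b$ we can choose $\gamma_k\in\frac12+\mathbb Z$, between $(d+1)^k-\frac12$ and $d(d+1)^k+\frac12$, such that a vector with $\tp(\mu)=k$ lies in $Z_k$ exactly when $\nu(\mu)<\gamma_k$. The $\gamma_k$ increase strictly, and $\gamma_k<\nu(\mu)$ whenever $\tp(\mu)>k$. Give $x_k$, $y_k$, $z_k$ the weights
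\[
0,\qquad \Omega-(d+1)^k,\qquad d\Omega-\gamma_k,
\]
where $\Omega$ is a large integer. The lowest term of $P_{j,\mu}$ is the monomial in (a). The lowest term of $F_\mu$ is either $y^\mu$, of weight $d\Omega-\nu(\mu)$, or some $z_kx^\mu/x_k$, of weight $d\Omega-\gamma_k$, because all other terms have weight at least $(d+1)\Omega-O(1)$. By the choice of the $\gamma_k$, it is the monomial in (b).
\end{proof}

Our last tool is a rule for deciding which full pieces to cut. It is the usual rounding of partial sums. For a family $\cF$ of full pieces of degree $d$ and dimensions $m_1\ge\dots\ge m_s$, and an integer $t\ge0$, put
\[
\Phi_t(\cF)=\sum_i\binom{m_i+d}{d+t}.
\]
Thus $\Phi_0$ is the total size, and $(d+1)\Phi_1=\sum m_ih_d(m_i)$. Cutting a piece of dimension $m$ lowers $\Phi_t$ by
\[
g_t(m)=\binom{m+d-1}{d+t-1}=\frac{d+t}{m+d}\binom{m+d}{d+t},
\]
and this is the value of $\Phi_t$, in degree $d-1$, on the slice.

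\begin{lem}\label{rounding}
Let $0<\theta\le1/(m_1+d)$, $R=\Phi_0(\cF)$ and $c=\theta dR$. There is a subsequence of $\cF$, the \emph{selection}, which starts with the first piece and has the following properties for all $t\ge0$.
\begin{itemize}
\item[(i)] The sum of $g_t(m_i)$ over the selection lies between $\theta(d+t)\Phi_t(\cF)$ and $\theta(d+t)\Phi_t(\cF)+g_t(m_1)$.
\item[(ii)] Take the longest initial part of the selection whose slices have total size at most $c$, and call this size $c'$. Cutting these pieces multiplies $\Phi_t(\cF)$ by at most $1-\frac{d+t}{d}\cdot\frac{c'}{R}$.
\item[(iii)] If $c'<c$, then $\cF$ has a piece whose dimension $m$ satisfies
\[
c-c'<h_{d-1}(m),\qquad m\left(1-\frac{h_{d-1}(m_1)}{c}\right)\le\frac{(d+1)\Phi_1(\cF)}{R}.
\]
\end{itemize}
\end{lem}

\begin{proof}
Put $f_i=\theta(m_i+d)\in(0,1]$, so that $\sum f_ig_t(m_i)=\theta(d+t)\Phi_t(\cF)$. Select $i$ when $\lceil f_1+\dots+f_i\rceil>\lceil f_1+\dots+f_{i-1}\rceil$. Then exactly $\lceil f_1+\dots+f_j\rceil$ of the first $j$ pieces are selected. Since $g_t(m_i)$ is nonincreasing in $i$, summation by parts gives, for every $j$,
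\begin{equation}\label{partial}
\sum_{i\le j}f_ig_t(m_i)\le\sum_{i\le j\text{ selected}}g_t(m_i)\le g_t(m_1)+\sum_{i\le j}f_ig_t(m_i).
\end{equation}
This proves (i).

The sum of $g_0(m_i)$ over the indices $i\le j$ cut in (ii) is either $c'$ or the middle term of (\ref{partial}) for $t=0$. In both cases it is at least $\frac{c'}{c}\sum_{i\le j}f_ig_0(m_i)$. The ratio $g_t(m)/g_0(m)$ is a positive multiple of $\binom mt$, so it is nondecreasing in $m$. Summing by parts again, we find that the cuts lower $\Phi_t$ by at least $\frac{c'}{c}\theta(d+t)\Phi_t(\cF)$. This is (ii).

If $c'<c$, then by (i) some selected piece is not cut. Let $j$ be the first one and put $m=m_j$. Then $c<c'+h_{d-1}(m)$, and (\ref{partial}) gives
\[
c<h_{d-1}(m_1)+\frac cR\sum_{i\le j}h_d(m_i).
\]
Since $m\sum_{i\le j}h_d(m_i)\le(d+1)\Phi_1(\cF)$, we obtain (iii).
\end{proof}

\section{Very small spaces}

For $0\le r\le n$ put
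\[
D_d(n,r)=h_d(n)-h_d(n-r-1).
\]
This is the dimension of $S^dV/S^dU$ when $\dim V/U=r+1$; in particular $D_d(n,r)\ge h_d(r)$. A \emph{list of type $(d,n,r)$} consists of a full piece of degree $d$ and dimension $n-r-1$, called the \emph{leading piece}, and further pieces of total size $D_d(n,r)$. For $r=n$ there is no leading piece. Such a list is independent in $\PP^n$ exactly when it gives a basis of $S^dV$.

The next proof combines two known ideas. One is the stationarity argument of \cite{BC23,BC25}, which goes back to {\AA}dlandsvik and Nenashev. The other is the degeneration of two disjoint spaces to a sundial \cite{HH,CCG10}.

\begin{prop}\label{small}
Let $d\ge2$, and consider a list of type $(d,n,r)$. Suppose that the pieces other than the leading one have size at most $e$ and width at most $r/2$, and that at most $X$ of them are not full. If
\[
D_d(n,r)\ge100\,(X+2e)\,e^5,
\]
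then the list is independent in $\PP^n$.
\end{prop}

\begin{proof}
Let the leading piece span $S^dU$. From now on we omit it, as well as any empty pieces, and work in $W=S^dV/S^dU$. Put
\[
D=\dim W,\qquad T=X+2e,\qquad f=3e,\qquad \Delta=Tf^2+1.
\]
Let $G\subset GL(V)$ be the stabilizer of $U$. For a piece of width at most $r+1$, the substitutions by vectors independent modulo $U$ form a dense $G$-orbit. So the piece spans a general $G$-translate of a subspace $F\subset S^dV'\subset W$, where $V'$ is a complement of $U$. Every nonzero vector of $F$ generates $W$ as a $G$-module. Indeed, it generates $S^dV'$ under $GL(V')$, and hence all powers $v^d$ with $v\notin U$ under $G$. In particular:
\begin{itemize}
\item[$(*)$] if $F\ne0$, a general translate of $F$ does not lie in a given proper subspace of $W$.
\end{itemize}

\medskip\noindent{\it Claim:} Consider pieces of width at most $r+1$ and size at most $f$, which are of at most $T$ kinds up to renaming the variables. If their total size is at most $D-\Delta$, then they are independent in $W$.

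\medskip\noindent{\it Proof of Claim:} Otherwise the span $F$ of one piece meets the span $A_0$ of the others nontrivially. By homogeneity we may regard $F$ as fixed. Let $A_j$ be obtained from $A_0$ by adding $j$ further general translates of each kind. Since $1\le\dim(F\cap A_j)\le f$, there is $1\le j\le f$ with $F\cap A_{j-1}=F\cap A_j$. Call this nonzero space $B$.

If we omit any one summand of $A_j$, the remaining ones still include a general configuration like that of $A_{j-1}$, so $B$ does not change. Hence $B$, as a rational function of the translates, is constant. For general $g\in G$ the sum $g^{-1}A_j$ is again general, and so $gB\subset A_j$. Thus $A_j=W$. This is impossible, since $\dim A_j\le D-\Delta+Tf^2<D$. The Claim is proved.

\medskip
Our list has at least $D/e-X$ full pieces, of at most $e$ different dimensions. So we can form $k$ disjoint pairs of full pieces, all of the same dimension $m$, with
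\[
k=\left\lfloor\frac{D/e-X}{2e}\right\rfloor\ge49\,Te^3\ge f(\Delta+f).
\]
Replace each pair by a \emph{sundial}: the piece formed by the monomials in $u_0,u_1,\dots,u_m$, the monomials in $u_0,v_1,\dots,v_m$, and $u_0^{d-1}w$. Its span is the limit of the span of the pair when a variable $v_0$ of the second piece is replaced by $u_0+\zeta w$ and $\zeta\to0$. So it suffices to show that the new list spans $W$.

Suppose that its general span is $A\ne W$. By the Claim, the list is independent once the $k$ monomials $u_0^{d-1}w$ are removed. Hence one of these $k$ monomials lies in the span of all the other monomials of the list. That span is $A$, and it does not depend on the general vector $w$. Therefore $u_0^{d-1}V\subset A$, and by symmetry this holds for every sundial. If we enlarge each sundial by a new variable $w'$ and the monomial $u_0^{d-1}w'$, the general span is thus still $A$.

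The enlarged list has total size $D+k$, and its pieces have width at most $r+1$ and size at most $f$. Delete pieces one at a time until the total size is at most $D-\Delta$. By the Claim, the remaining pieces span a subspace of codimension less than $\Delta+f$. We have deleted at least $k/f\ge\Delta+f$ pieces. By $(*)$, putting them back fills $W$, a contradiction.
\end{proof}

\section{Larger spaces}

Throughout this section
\[
\kappa=10^{40},\qquad q=2400,\qquad \beta=\frac{200}{\kappa},\qquad \alpha_d=\frac{\exp(1/d-1)}{\kappa^2}.
\]
Note that $q\beta\le1$ and $\frac1{3\kappa^2}\le\alpha_d\le\frac1{\kappa^2}$. We call a list of type $(d,n,r)$ \emph{admissible} if $r\ge\kappa d$ and the pieces other than the leading one are divided into three classes as follows.
\begin{itemize}
\item[(A1)] There are at most $q$ \emph{exceptional} pieces, each of width at most $\beta(r-qd)$.
\item[(A2)] The \emph{leftover} pieces have width at most $\beta r/4$. Their total width is at most $300n$ if $r<n$, and at most $900n$ if $r=n$.
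\item[(A3)] The \emph{regular} pieces are full. If $r<n$, they have dimension at most $r/(3\kappa^2)$. If $r=n$, their family satisfies
\begin{equation}\label{moments}
\Phi_t\le\alpha_d^{\,t}\binom{n+d}{d+t}\qquad\text{for }1\le t\le d.
\end{equation}
\end{itemize}
Observe that $\beta(r-qd)\ge\beta r/2$.

\begin{rem}\label{widths}
Let $r=n\ge\kappa d$. If all regular pieces have dimension at most $n/(3\kappa^2)$, then (\ref{moments}) holds, because
\[
\binom{m+d}{d+t}\Big/\binom{n+d}{d+t}\le\Big(\frac mn\Big)^t\,\frac{h_d(m)}{h_d(n)}.
\]
In the other direction, suppose that $\Phi_d\le\kappa^{-2d}\binom{n+d}{2d}$. A regular piece of dimension $m\ge d$ then satisfies
\[
\Big(\frac{m-d+1}{n-d+1}\Big)^{2d}\le\binom{m+d}{2d}\Big/\binom{n+d}{2d}\le\kappa^{-2d}.
\]
So $m+1\le d+n/\kappa\le2n/\kappa$, which is also true if $m<d$. Hence the regular pieces of any admissible list have width at most $2r/\kappa$.
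\end{rem}

We collect the estimates that we need for $d\ge2$ and $r\ge\kappa d$. Write $D=D_d(n,r)$, $D'=D_{d-1}(n,r)$ and $\rho=D'/D$. Applying (\ref{pascal}) to $D=\sum_{i=0}^rh_{d-1}(n-i)$ and to the definition of $D$, we get
\begin{equation}\label{rho}
\frac{d-1}{n+d-1}\le\rho\le\frac{d}{n+d},
\end{equation}
with equality on the right if $r=n$. Put
\[
\eps=\frac1{100d^2},\qquad\eta=(2\beta)^{d-1},\qquad\text{so that}\quad 10^4d^2\eta\le\eps.
\]
Since $d/r\le\beta$, we have $h_{d-1}(\beta r)\le\eta\,h_{d-1}(r)\le\eta D'$. Hence a piece of width $w\le\beta r$ satisfies
\begin{equation}\label{sizes}
\text{size of any slice}\le\eta D',\qquad \text{size of the piece}\le w\eta D'\le\frac{wd\eta}{n+d}\,D.
\end{equation}

\begin{prop}\label{induction}
Every admissible list of type $(d,n,r)$ is independent in $\PP^n$.
\end{prop}

\begin{proof}
We use induction on $d$ and, for fixed $d$, on $n$. For $d=1$ the list consists of $n+1$ distinct variables and there is nothing to prove. Let $d\ge2$, and consider an admissible list of type $(d,n_0,r_0)$. There are two cases, which we treat together.

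\smallskip
\noindent{\it Case 1}: $r_0=n_0$. Put $n_1=\kappa d$.

\noindent{\it Case 2}: $r_0<n_0$. Put $n_1=\max\{r_0,\lceil n_0/2\rceil\}$.

\smallskip
We will make cuts in successive \emph{steps} $n=n_0,n_0-1,\dots,n_1+1$. At \emph{stage} $n$ we have a list of type $(d,n,r)$, where $r=\min\{r_0,n\}$, and step $n$ replaces it by its trace. The symbols $D,D',\rho$ refer to the current stage, and $D_0$ is the initial value of $D$. In Case 2 the leading piece is cut at every step. In both cases the slices of the other pieces must have total size exactly $D'$.

\medskip\noindent{\it Preparation of the list.} At stage $n_0$ put $Y=16(d+1)(n_0+d)$. Call a family of regular pieces \emph{sparse} if, for every $w\ge1$, at most $2Y/w$ of them have width at least $w$. A full piece of width $a$ has size $\sum_{w=1}^ah_{d-1}(w-1)$, and $h_{d-1}(w-1)/w$ is nondecreasing in $w$. So a sparse family whose largest width is $a$ has total size at most
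\[
2Yh_{d-1}(a-1)\le2Y\eta D'\le32d(d+1)\eta D_0\le\eps D_0/2.
\]
The exceptional and leftover pieces have total width at most $901n_0$, and so total size at most $\eps D_0/2$, by (\ref{sizes}). Hence the family of all regular pieces is not sparse.

Let $b\ge1$ be the largest integer such that at least $Y/b$ regular pieces have width at least $b$. Then $b\le2r_0/\kappa$, so $p=(n_0+d)/b$ is at least $\kappa/2$. By maximality, more than $Y/(2b)=8(d+1)p$ regular pieces have width in $[b,2b)$. From these we take $N=\lceil7p\rceil\le8p$ groups of $d+1$ pieces, and we replace each group by an adjustable piece. By Lemma \ref{collision} it is enough to treat the new list. Each adjustable piece has its own parameters $c_1,\dots,c_b$, which we will choose along the way.

From now on the regular pieces are those that have not been used. Let $\cL$ be the family of those of width greater than $b$, and $\cS$ the family of the others. A piece stays in its family when it is cut. The used pieces together with $\cL$ form a sparse family: for $w>b$ this follows from maximality, and for $w\le b$ from $Y/(2b)+Y/(b+1)\le2Y/w$. Therefore, at stage $n_0$,
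\begin{equation}\label{start}
\Phi_0(\cL)\le\eps D_0,\qquad R_0:=\Phi_0(\cS)\ge(1-\eps)D_0.
\end{equation}

\medskip\noindent{\it Cutting the exceptional and leftover pieces.} Number the exceptional pieces by distinct residues modulo $q$. Cut the $j$-th one, at any variable, in the steps with $n\equiv j\pmod q$. By stage $n$ it has disappeared, or has lost at least $\lfloor(n_0-n)/q\rfloor\ge\beta(n_0-n-q)$ variables. So in both cases its width is at most $\beta(r-q(d-1))$.

Divide the leftover pieces into $2000$ groups, each of total width at most $900n_0/2000+\beta r_0\le0.46\,n_0$. At every step cut one piece from each group that is not yet exhausted. These pieces have disappeared once $n\le0.54\,n_0$. Until then they have width at most $\beta r/2$ and total width at most $1800n$.

\medskip\noindent{\it Cutting the adjustable pieces.} Put $\tau=(n+d)/p$, so that $\tau=b$ at stage $n_0$. Set
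\[
\sigma_{-1}=\tfrac18,\qquad\sigma_0=\tfrac14,\qquad\sigma_k=\max\{k-1,\tfrac12\}\ \ (1\le k<b),\qquad\sigma_b=b.
\]
For $k=b,b-1,\dots,0$, \emph{round $k$} consists of the integers $n$ with $\sigma_{k-1}<\tau\le\sigma_k$. Its length $\ell$ satisfies $p/8-1\le\ell\le2p+1$, and so $3\le N/\ell\le60$. During round $k$ each adjustable piece is cut at the variables
\[
z_k,\ x_{b+k},\ y_{b+k}\quad(\text{if }k\ge1),\qquad x_{k+1},\ y_{k+1}\quad(\text{if }k<b).
\]
The $j$-th piece is cut at the $i$-th of these variables in the step of the round with $n\equiv i+j\pmod\ell$. We follow this schedule until we reach stage $n_1$. No piece is cut twice in a step, and each step cuts at most $300$ adjustable pieces. If $k\ge1$, at least three of them are cut at $z_k$.

The monomials of an adjustable piece that depend on $c_1,\dots,c_k$ involve only variables of index at most $k$. Hence the slice at $z_k$ has size exactly $c_k$, and the other slices of round $k$ depend only on $c_{k+1},\dots,c_b$. We may therefore choose $c_k$ in the step in which $z_k$ is cut. Parameters not chosen by stage $n_1$ are set equal to $0$.

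In round $k$ we have $k\le\tau+2$. Also $\tau\le4r/\kappa$ and $r\ge2\kappa$. So each adjustable piece has width at most
\[
5k+2\le5\tau+12\le26r/\kappa\le\beta r/4,
\]
and their total width is at most
\begin{equation}\label{total}
8p(5\tau+12)\le9n\,(5+12/\tau)\le909n.
\end{equation}
Once $\tau\le\frac18$ they have disappeared.

To sum up, at every stage the exceptional, leftover and adjustable pieces have width at most $\beta(r-q(d-1))$ and total width at most $3000n$. By (\ref{sizes}) their total size is at most $\eps D$. At most $2301$ of them are cut in a step.

\medskip\noindent{\it Cutting the regular pieces.} Suppose that we have reached a stage $n>n_1$, and that at all stages so far
\begin{equation}\label{invariant}
\Phi_0(\cL)\le\eps D\quad\text{and the regular pieces have width at most }2r/\kappa.
\end{equation}
Then $R=\Phi_0(\cS)$ satisfies $(1-2\eps)D\le R\le D$.

In $\cL$ we cut the whole selection of Lemma \ref{rounding} for $\theta=\rho/d$. By part (i) of that lemma, the slices have total size at most $(\eps+\eta)D'$, and $\Phi_t(\cL)$ is multiplied by at most $1-\frac{d+t}{d}\rho$. Taking $t=0$, we see that the first half of (\ref{invariant}) persists.

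Subtract from $D'$ the sizes of all the slices fixed so far in this step, other than that of the leading piece and those at variables $z_k$. The result is an integer $c$ with
\[
(1-2\eps)D'\le c\le D'.
\]
In $\cS$ we make the cuts of Lemma \ref{rounding}(ii) for
\begin{equation}\label{theta}
\theta=\frac{c}{dR}\le\frac1{(1-2\eps)(n+d)};
\end{equation}
the lemma applies by (\ref{invariant}). Let $c'\le c$ be the total size of these slices. By Lemma \ref{rounding}(iii) and (\ref{sizes}) we have $c-c'\le\eta D'$. Hence $\omega=c'/R$ satisfies
\begin{equation}\label{omega}
(1-3\eps)\rho\le\omega\le2/\kappa.
\end{equation}

\medskip\noindent{\it Claim:} The parameters $c_k$ of the pieces cut at $z_k$ in this step can be chosen with sum $c-c'$.

\medskip\noindent{\it Proof of Claim:} We may assume $c'<c$. In every step $R$ is multiplied by $1-\omega$, and $\Phi_1(\cS)$ by at most $1-(1+\frac1d)\omega\le(1-\omega)^{1+1/d}$. The pieces of $\cS$ have dimension less than $b$, so by (\ref{start})
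\[
\frac{(d+1)\Phi_1(\cS)}{R}\le b\Big(\frac{R}{R_0}\Big)^{1/d}\le b\Big(\frac{D}{(1-\eps)D_0}\Big)^{1/d}.
\]
Note that $\tau/b=(n+d)/(n_0+d)$. In Case 1 we have $D/D_0=h_d(n)/h_d(n_0)\le(\tau/b)^d$. In Case 2 we have $\tau/b\ge\frac12$, and since every step multiplies $D$ by $1-\rho$, (\ref{rho}) gives
\[
D/D_0\le h_{d-1}(n)/h_{d-1}(n_0)\le(\tau/b)^{d-1}\le2(\tau/b)^d.
\]
Every slice of $\cS$ has size at most $\eta D'\le\eps c$. So Lemma \ref{rounding}(iii) gives an integer $m\le b-1$ with
\[
1\le c-c'<h_{d-1}(m),\qquad m\le\Big(\frac{2}{(1-\eps)^{d+1}}\Big)^{1/d}\tau\le3^{1/d}\tau.
\]
In particular $m\ge1$, so $b\ge2$ and $\tau>\frac12$. Thus $n$ belongs to a round $k\ge2$. If $k=b$ then $m\le k-1$, and if $k<b$ then $\tau\le k-1$. In either case $m\le3^{1/d}(k-1)$, and so
\[
c-c'<h_{d-1}(m)\le3\,h_{d-1}(k-1).
\]
At least three parameters $c_k$ are available, and each can be any integer from $0$ to $h_{d-1}(k-1)$. The Claim follows.

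\medskip
With this choice the residual has type $(d-1,n,r)$, and the trace has the type required at stage $n-1$. We must still show that the second half of (\ref{invariant}) persists. In Case 2 this is clear, as $r$ is constant. In Case 1 it comes from the following estimate.

\medskip\noindent{\it The moments in Case 1.} Let $n\ge n_1$ be any stage that has been reached. For $n<j\le n_0$ let $\rho_j=d/(j+d)$ and $\omega_j$ be the values of $\rho$ and $\omega$ in step $j$. Fix $1\le t\le d$, and put
\[
\lambda=1+t/d,\qquad\psi(u)=\log(1-\lambda u)-\lambda\log(1-u).
\]
For $0\le u\le2/\kappa$ we have
\[
0\ge\psi'(u)=-\frac{\lambda(\lambda-1)u}{(1-u)(1-\lambda u)}\ge-\frac{3tu}{d}.
\]
So (\ref{omega}) gives
\[
\sum_j\big(\psi(\omega_j)-\psi(\rho_j)\big)\le\sum_{j>n}\frac{9\eps td}{(j+d)^2}\le\frac{9\eps td}{n+d}\le\eps t.
\]
Moreover $\prod(1-\omega_j)=R/R_0\le(1-\eps)^{-1}\prod(1-\rho_j)$, by (\ref{start}). Hence
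\[
\prod_j(1-\lambda\omega_j)\le\frac{\exp(\eps t)}{(1-\eps)^{\lambda}}\prod_j(1-\lambda\rho_j)\le\exp(4\eps t)\prod_j(1-\lambda\rho_j).
\]
Since $1-\lambda\rho_j=\frac{j-t}{j+d}$, the last product equals $\binom{n+d}{d+t}/\binom{n_0+d}{d+t}$. Step $j$ multiplies $\Phi_t(\cS)$ by at most $1-\lambda\omega_j$ and $\Phi_t(\cL)$ by at most $1-\lambda\rho_j$. Using (\ref{moments}) at stage $n_0$, we conclude that at stage $n$
\begin{equation}\label{moments2}
\Phi_t(\cS)+\Phi_t(\cL)\le\big(\alpha_d\exp(4\eps)\big)^t\binom{n+d}{d+t}.
\end{equation}
As $\alpha_d\exp(7\eps)\le\alpha_{d-1}\le\kappa^{-2}$, Remark \ref{widths} shows that (\ref{invariant}) persists. Thus all the steps can be carried out.

\medskip\noindent{\it The residuals.} In the residual of step $n$ we declare exceptional the first slice of $\cL$, the first slice of $\cS$, and the slices of the exceptional, leftover and adjustable pieces. There are at most $2303\le q$ of these, each of width at most $\beta(r-q(d-1))$. The remaining slices of $\cL$ and $\cS$ are declared regular.

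In Case 2 they clearly satisfy (A3). In Case 1, by Lemma \ref{rounding}(i), (\ref{theta}) and (\ref{moments2}), the value of $\Phi_t$ on their family is at most
\[
\frac{d+t}{(1-2\eps)(n+d)}\big(\alpha_d\exp(4\eps)\big)^t\binom{n+d}{d+t}\le\alpha_{d-1}^{\,t}\binom{n+d-1}{d-1+t}.
\]
So every residual is admissible, and it is independent by induction on $d$. In each step the cut pieces which are not full have total width at most $q\beta r\le n$. By Lemma \ref{horace}, it only remains to show that the list at stage $n_1$ is independent in $\PP^{n_1}$.

\medskip\noindent{\it The last trace in Case 1.} Here $r=n_1=\kappa d$. Every piece has width at most $\beta n_1=200d$, and so size at most $h_d(200d)\le600^d$. At most $3000\kappa d$ pieces are not full. For $d\ge2$ we have $\kappa^{d-1}\ge10^{20d}\ge2000^d\,600^{6d}$, and hence
\[
D\ge\kappa^d\ge4\cdot10^5\,\kappa d\cdot600^{6d}\ge100\,(3000\kappa d+2\cdot600^d)\,600^{5d}.
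\]
So Proposition \ref{small} applies with $e=600^d$.

\medskip\noindent{\it The last trace in Case 2.} Here $r=r_0$ and $\tau\ge\frac12$. By (\ref{total}) the adjustable pieces have total width at most $261n_1$. We add them to the leftover pieces. If $n_1>r_0$, then $n_1=\lceil n_0/2\rceil$ and the old leftover pieces have disappeared. If $n_1=r_0$, the old ones have total width at most $300n_0\le600n_1$. So (A2) holds. Conditions (A1) and (A3) are inherited from the original list, by Remark \ref{widths} when $n_1=r_0$. The list is therefore admissible, and it is independent by induction on $n$.
\end{proof}

We can now prove our main result.

\begin{thm}\label{main}
Let $C=10^{81}$, $s\ge2$ and $m_1\ge\dots\ge m_s\ge0$, and suppose that
\[
m_1+C\,m_2<n.
\]
Let $\Lambda\subset\PP^n$ be a generic configuration of linear spaces of dimensions $m_1,\dots,m_s$. Then, for every $d\ge0$,
\[
\dim(I_\Lambda)_d=\max\left\{\binom{n+d}{d}-\sum_{i=1}^s\binom{m_i+d}{d},\ 0\right\}.
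\]
\end{thm}

\begin{proof}
The statement is clear for $d\le1$. It is also clear for $m_2=0$, since a generic point imposes one condition on any nonzero linear system. So let $d\ge2$ and $m_2\ge1$, and put $r=n-m_1-1\ge Cm_2$.

Start from the list of full pieces of dimensions $m_1,\dots,m_s$. If its total size is less than $h_d(n)$, add full pieces of dimension $0$. If it is greater, discard monomials, emptying one piece at a time and never touching the first. We obtain a list of type $(d,n,r)$ in which at most one piece is not full, and all pieces but the leading one have width at most $m_2+1\le2r/C$. It suffices to show that this list is independent in $\PP^n$.

If $r\ge\kappa d$, the list is admissible, because $C\ge3\kappa^2$; the piece which is not full, if there is one, is exceptional. So Proposition \ref{induction} applies.

Now let $r<\kappa d$. Put $e=h_d(m_2)$, $D=D_d(n,r)$ and $\gamma=\log(1+d/r)\ge1/(2\kappa)$. For integers $m\ge0$ we have $\log h_d(m)=\sum_{j=1}^m\log(1+d/j)$. Hence $\log D\ge\log h_d(r)\ge r\gamma$, while
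\[
\log e\le\sum_{j=1}^{m_2}\Big(\gamma+\log\frac rj\Big)\le m_2\Big(\gamma+1+\log\frac r{m_2}\Big)\le\frac rC\,(\gamma+1+\log C)\le\frac{r\gamma}{7}.
\]
Thus $e^7\le D$. As $D\ge r\ge300^7$, we get $D\ge300e^6$, and Proposition \ref{small} applies with $X=1$.
\end{proof}

\section{An application: sums of forms in few variables}

Section 5 of \cite{CCG12} asks when every form of degree $d$ is a sum of forms in prescribed sets of linear forms, and answers the question for $d=2$ and generic linear forms. In the range of Theorem \ref{main} we can answer it in every degree.

\begin{cor}
Let $n,m_1,\dots,m_s$ be as in Theorem \ref{main}, let $d\ge1$, and let $l_{i,j}$, for $1\le i\le s$ and $0\le j\le m_i$, be generic linear forms in $n+1$ variables. Every form of degree $d$ in these variables can be written as
\[
f_1(l_{1,0},\dots,l_{1,m_1})+\dots+f_s(l_{s,0},\dots,l_{s,m_s}),
\]
with forms $f_i$ of degree $d$, if and only if $\sum_i\binom{m_i+d}{d}\ge\binom{n+d}{d}$. Such an expression, when it exists, is unique if and only if $\sum_i\binom{m_i+d}{d}\le\binom{n+d}{d}$.
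\end{cor}

\begin{proof}
Let $V$ be the space of linear forms and $U_i=\langle l_{i,0},\dots,l_{i,m_i}\rangle$. The two properties are the surjectivity and the injectivity of the sum map $\bigoplus_iS^dU_i\to S^dV$. By Theorem \ref{main}, this map has maximal rank.
\end{proof}

\end{document}
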